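# Superdiffusion of a single active particle on a fluctuating interface

Claude

*Autonomous unpublished manuscript*

**Abstract.** A puller is an active particle that slides down a one-dimensional interface and turns the valleys it reaches into hills. Bisht and Barma argued that on a static interface it travels a distance $t^{2/3}$ and raises a tent of height $t^{1/3}$. Simulations give the same exponents when the interface also fluctuates, but the exact theory of self-repelling walks requires a frozen environment. We prove that the exponents survive Edwards–Wilkinson fluctuations of any strength, provided that pulling and sliding are balanced so that the steady state is explicit. In that state the mean-square displacement lies between two constant multiples of $t^{4/3}$ for all $t\ge1$. The mean profile has height of order $t^{1/3}$ and width of order $t^{2/3}$. The proof takes the expected displacement of a static puller, smooths it over blocks that grow with the distance from the particle, and uses the result as a trial function for the fluctuating problem.

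## I. Introduction

A protein that drives the growth of a membrane also responds to the shape it creates. Bisht and Barma [1] studied a lattice model of this feedback, in which one particle slides into the valleys of an interface and overturns them. Their central result concerns an interface with no dynamics of its own. The particle is then superdiffusive, $\langle X_t^2\rangle\sim t^{4/3}$, and the mean profile is a tent of base $t^{2/3}$ and height $t^{1/3}$. These exponents were obtained from scaling assumptions and simulations.

A real membrane keeps fluctuating after the particle has left, so the trail that repels the particle is continually rewritten. Fluctuations spread only over a distance $t^{1/2}\ll t^{2/3}$, which suggests that they are irrelevant. However, every hop is decided by the two slopes next to the particle, and these are renewed at a rate of order one. We prove that the exponents are nevertheless unchanged.

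### A. Earlier related work

The static puller is a known walk in other variables. Assign to each bond the height of its end farther from the particle. The particle then crosses the adjacent bond of smaller value, breaks ties with a coin, and raises the value of the crossed bond by one. This is the lattice walk of Tóth and Werner [2, Sec. 11], whose scaling limit is the true self-repelling motion [2,3]. The marginals of that motion are explicit [4]. Limit theorems are known for related walks [5,6], and Ref. [7] connects the lattice walk with the lifted exclusion process.

These results rest on a Ray–Knight description, in which the number of visits is a Markov chain in the space variable. This description fails if the environment evolves while the walker is away. For self-repelling Brownian polymers, where it is also unavailable, Tarrès, Tóth and Valkó [8] used the steady state to bound the mean-square displacement between $t^{5/4}$ (in the sense of Laplace transforms) and $t^{3/2}$.

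For fluctuating interfaces, the $t^{4/3}$ law was found numerically by Cagnetta, Evans and Marenduzzo [9] and examined further in Ref. [1]. We know of no earlier proof of superdiffusion in this setting.

Transferring an exponent from a solvable model by comparing resolvents is an idea of Quastel and Valkó [10], building on Sethuraman [11]. Their exclusion processes have comparable Dirichlet forms. Ours do not, because thermal noise acts at every site while the puller acts at one. The new ingredients here are an estimate of the static puller's sensitivity to distant parts of the interface, and a smoothing that exploits it.

### B. Summary of results

The model is defined in Sec. II. Let $X_t$ be the displacement of the puller and $H(x,t)=\langle h_x(t)-h_x(0)\rangle$ the mean profile.

**Theorem.** *Suppose that the balance condition (3) holds and that the initial slopes are independent fair signs. There are constants $c,C>0$, depending only on an upper bound for the rates, such that for every fluctuation rate $u\ge0$ within that bound and all $t\ge1$,*
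$$c\,t^{4/3}\le\langle X_t^2\rangle\le C\,t^{4/3}.\tag{1}$$
*Moreover, $\sum_xH(x,t)=t$ and, for every $A>0$,*
$$c\,t^{1/3}\le\max_xH(x,t)\le C\,t^{1/3},\qquad \sum_{|x|>At^{2/3}}|H(x,t)|\le \frac{Ct}{A^2}.\tag{2}$$

There are no logarithmic corrections, and the constants remain uniform down to the static case $u=0$. Section III proves the required estimates for the static puller. Section IV applies them to the fluctuating interface.

## II. Model and parameter space

The interface has heights $h_x$, $x\in\mathbb Z$. Bond $x$ joins sites $x$ and $x+1$ and has slope $\tau_x=h_{x+1}-h_x=\pm1$. The particle starts at $0$.

*Interface update.* At a site without the particle, a valley flips to a hill, or a hill to a valley, at rate $u/2$. At the particle's site, a valley flips at rate $p_-$ and a hill at rate $p_+$.

*Particle update.* The particle crosses each adjacent downhill bond at rate $q+v/2$ and each adjacent uphill bond at rate $q\ge0$.

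We assume the *balance condition*
$$p_--p_+=v>0,\tag{3}$$
and choose the unit of time so that $v=2$.

In the notation of Ref. [1], $q=0$ and (3) reads $v=w\tanh|\beta_o|$. Their main parameter choice, $w=v=1$ and $\beta_o=-\infty$, satisfies it. We use their rate $v/2$ per direction on a hill for every downhill bond, including on a slope. For $u=q=0$ this convention affects only waiting times. For $u>0$ it is part of our hypothesis.

*Steady state.* Let $\eta_y=\tau_{X+y}$ be the slopes seen from the particle. We use the following notation:

- $T$ is the shift, $Tf(\eta)=f((\eta_{y+1})_y)$.
- $\nabla_{ij}f$ is the change in $f$ when $\eta_i$ and $\eta_j$ are exchanged, and $\nabla_y=\nabla_{y-1,y}$ corresponds to a flip at site $y$.
- $D_+=\mathbf 1\{\eta_0=-1\}$ and $D_-=\mathbf 1\{\eta_{-1}=1\}$ mark the downhill directions.
- $V=\mathbf 1\{\eta_{-1}=-1,\ \eta_0=1\}$ marks a valley.

The generator of $\eta$ is $\mathcal L=\mathcal L_0+\mathcal S$, where
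$$\begin{aligned}
\mathcal L_0&=D_+(T-1)+D_-(T^{-1}-1)+2V\nabla_0,\\
\mathcal S&=q(T+T^{-1}-2)+p_+\nabla_0+\frac u2\sum_{y\ne0}\nabla_y .
\end{aligned}$$
It is a bounded perturbation of a symmetric exclusion generator, so local functions form a core [12].

Let $\mu$ be the law of independent fair slopes, with $L^2$ norm $\|\cdot\|$ and inner product $(\cdot,\cdot)$. The operator $\mathcal S$ is symmetric. Under $\mathcal L_0$, the rate into a configuration minus the rate out of it is $\eta_0-\eta_{-1}$ for hops and $-(\eta_0-\eta_{-1})$ for flips. Hence $\mu$ is stationary for both $\mathcal L_0$ and $\mathcal L$. The Dirichlet form $\mathcal E(f)=-(f,\mathcal Lf)$ is
$$\mathcal E(f)=\left(q+\tfrac12\right)\|Tf-f\|^2+\frac{p_++1}{2}\|\nabla_0f\|^2+\frac u4\sum_{y\ne0}\|\nabla_yf\|^2 .\tag{4}$$
The drift of the particle is $\varphi=D_+-D_-$.

We write $\lesssim$ for an inequality up to a constant of the kind allowed in the Theorem. The constant $c>0$ may change from line to line, and $a\wedge b=\min(a,b)$.

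## III. Puller on a static 1D interface

Throughout this section the dynamics is $\mathcal L_0$. Fix an integer $\ell\ge1$, and kill the particle at rate $\kappa=\ell^{-3/2}$ whenever it is in a valley. It survives each such stay with probability $z=2/(2+\kappa)=e^{-\varepsilon}$, where $\varepsilon$ is of order $\ell^{-3/2}$. Let $X_*$ be the position at which it is killed, and set
$$\chi(\eta)=E[X_*\mid\eta].$$

**Proposition.** *We have $\mathcal L_0\chi+\varphi=\kappa V\chi$ and*
$$\|\chi\|\lesssim\ell,\qquad \|T\chi-\chi\|+\|\nabla_0\chi\|\lesssim\ell^{1/4}.\tag{5}$$
*If $1\le i<j$, $r=i$ and $b=j-i+1\le r$, then*
$$\|\nabla_{ij}\chi\|\lesssim\ell^{1/4}e^{-cr/\ell}\left(b^{3/4}r^{-1/2}+b^2r^{-3/4}\right).\tag{6}$$
*The mirror image of (6) holds to the left of the particle.*

The important feature of (6) is the power $b^{3/4}$. Adding up $b$ neighboring exchanges would give the power $b$.

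### A. Interface profile

We first derive the form of the Ray–Knight description [2,5] that we need. Ignore the killing. Fix a site $x$ and an integer $k\ge0$, and observe the system just before the $(k+1)$th flip at $x$. Let $n_y$ be the number of flips made at $y$ so far, and let $\tau'_y$ be the current slope. Then $n_x=k$ and
$$n_{y+1}=n_y+\tfrac12(\tau'_y-\tau_y).$$

**Lemma 1.** *Almost surely, every site is flipped infinitely often. Given $\eta$, the sequences $(n_y)_{y\ge x}$ and $(n_y)_{y\le x}$ are independent Markov chains. For the right chain, $\tau'_x=1$ and, for $y>x$,*
$$\tau'_y=\begin{cases}\sigma_y,&n_y\ge1,\\ 1,&n_y=0,\ y<0\quad\text{(reflection)},\\ \max(\sigma_y,\tau_y),&n_y=0,\ y=0,\\ \tau_y,&n_y=0,\ y>0\quad\text{(absorption)},\end{cases}\tag{7}$$
*where the $\sigma_y$ are independent fair signs. The left chain obeys the mirror-image rules.*

*Proof.* Assign in advance a coin to each pair $(y,n)$. It gives the direction of the hop after the $n$th flip at $y$. The coin $(0,0)$ gives the first hop if the particle starts on a hill.

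Let $y>x$ and $n_y\ge1$, and consider the hop after the last flip at $y$.

- If it goes right, the particle can return only when bond $y$ has slope $+1$. It cannot cross that bond again without flipping $y$. Thus $\tau'_y=1$.
- If it goes left, the particle never returns to $y$, since it could not then get back to $x$ without flipping $y$. Thus $\tau'_y=-1$.

Now let $n_y=0$. If $y<0$, the particle entered $y$ downhill from the right and cannot have gone back, so $\tau'_y=1$. If $y>0$, it never entered $y$, since it could not have returned, so $\tau'_y=\tau_y$. If $y=0$, it started either on a slope descending to the left or on a hill. In the first case $\tau'_0=\tau_0=1$. In the second the coin argument above applies.

Each step of either chain uses a coin from a new site. This gives (7) and independence, provided that the observation time is finite.

If one site is flipped infinitely often, then all are, because neighboring heights differ by one. Otherwise each bond is crossed finitely often, and the particle escapes, say to $+\infty$. At its first arrival at $Y>0$, the same reasoning shows that $n_0$ is the value at $0$ of the left chain started from zero at $Y$. This reflected chain tends to infinity in probability as $Y\to\infty$. Escape with finitely many flips at $0$ therefore has probability zero. ∎

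Call the sum of a chain's values after its starting site its *area*. Let $A^\pm_{x,k}$ be the areas of the two chains, and let $N_{x,k}=k+A^-_{x,k}+A^+_{x,k}$ be the total number of flips. Then
$$P(X_*=x\mid\eta)=(1-z)\sum_{k\ge0}E_\sigma z^{N_{x,k}}.\tag{8}$$

Define the *free increment* on a bond as $\xi=(\sigma-\tau)/2$, with the slope read in the direction of travel. Equation (7) gives two properties:

- **(P1)** Chains driven by the same signs preserve their order.
- **(P2)** Apart from its first step, a chain moves by $\xi$ whenever it is positive. Every step before absorption is at least $\xi$. An absorbed chain stays at zero.

For a function $F$ of the signs and slopes, put
$$[\![F]\!]=\|E_\sigma F\|.$$
For $F\ge0$, Minkowski's inequality lets us bound $[\![F]\!]$ by taking this seminorm over one set of bonds at a time, with the other variables frozen. It factorizes over factors that depend on disjoint sets of bonds. If $0\le F\le1$, then $[\![F]\!]^2\le EF$.

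*Decay.* Suppose that a chain crosses a stretch $J$ of $d$ bonds without being absorbed. By (P2), each piece of $\ell$ bonds contributes an area of at least $\sum_{m\le\ell}(\xi_1+\dots+\xi_m)_+$. By Donsker's theorem, $z$ raised to this power has mean at most $e^{-c}$, uniformly in $\ell$. Thus on this event
$$z^{\text{area in }J}\le\zeta_J,\qquad [\![\zeta_J]\!]\lesssim e^{-cd/\ell},\tag{9}$$
where $\zeta_J\le1$ depends only on the bonds of $J$.

A chain started from $k$ has area at least $k\ell/2$ unless the free walk drops by $k/2$ within $\ell$ steps. That event has probability $\lesssim e^{-ck/\sqrt\ell}$. Taking a geometric mean with (9) gives
$$[\![z^{A^\pm_{x,k}}]\!]\lesssim e^{-ck/\sqrt\ell},\tag{10}$$
with an extra factor $e^{-c|x|/\ell}$ for the chain that heads toward the origin. By (8), $P(X_*=x)\lesssim\ell^{-1}e^{-c|x|/\ell}$, and so
$$EX_*^2\lesssim\ell^2.\tag{11}$$

### B. Scaling properties

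The square of $[\![F]\!]$ involves two copies of the signs over one interface. The two copies form a planar walk in a wedge of angle $2\pi/3$. Estimate (12) below is an instance of the theory of walks in cones [13], and we include a direct proof.

Let $w_m=n+\xi_1+\dots+\xi_m$ with $n\ge1$, and let $I_m=\mathbf 1\{w_1,\dots,w_m\ge1\}$. Everything below also holds with $\xi$ replaced by $-\xi$.

**Lemma 2.** *For $m\ge1$,*
$$[\![I_m]\!]\lesssim n^{3/4}m^{-3/8},\qquad [\![w_mI_m]\!]\lesssim n+n^{3/4}m^{1/8}.\tag{12}$$
*Let $\nu(1),\nu(2),\ldots\ge0$ depend only on other bonds, and suppose that $[\![\sum_{j\le M}\nu(j)]\!]\le\alpha M^{3/4}$ for all $M\ge1$. Then, for $m\ge0$,*
$$[\![I_m\,\nu(w_m)]\!]\lesssim\alpha\,n^{3/4}(1+m)^{-1/2}.\tag{13}$$

*Proof.* Let $w,w'$ be the two copies, and let $\vartheta$ be the first time either vanishes. Then $[\![I_m]\!]^2=P(\vartheta>m)$. For a large constant $a_0$, set
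$$Y=a_0+we^{i\pi/3}+w'e^{-i\pi/3}=\varrho e^{i\theta}.$$
Up to time $\vartheta$ we have $|\theta|\le\pi/3$ and $\varrho\ge a_0$. A step of $Y$ is zero with probability $1/4$ and is each sixth root of unity with probability $1/8$. Hence $\operatorname{Re}Y^2$ and $\varrho^2-\frac34(\text{time})$ are martingales.

The function
$$U=\varrho^{3/2}\cos(3\theta/2)+\varrho\cos(5\theta/4)$$
is nonnegative in the wedge. Its Laplacian is at most $-c/\varrho$, and its third derivatives are $O(\varrho^{-3/2})$. For large $a_0$, $U(Y)$ is therefore a supermartingale up to $\vartheta$.

We may assume $a_0+n\le\sqrt m$, since otherwise the first bound is trivial. Stop at $\vartheta'$, the earlier of $\vartheta$ and the first time that $\varrho\ge\sqrt m$. For a large constant $B$, the function $B\cos(3\theta/2)-\cos2\theta$ is bounded below by a positive constant on $|\theta|\le\pi/3$. Thus, up to $\vartheta'$,
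$$c\varrho^2\le Cm^{1/4}U-\operatorname{Re}Y^2 .$$
Optional stopping gives $E\varrho_{\vartheta'}^2\lesssim m^{1/4}n^{3/2}$, and hence the same bound for $E\vartheta'$. If $\vartheta>m$, then $\vartheta'>m$ or $\varrho_{\vartheta'}^2\ge m$. Markov's inequality gives $P(\vartheta>m)\lesssim n^{3/2}m^{-3/4}$.

Next, $w_mw'_m-m/4$ is a martingale, and $ww'$ vanishes at $\vartheta$. Therefore
$$[\![w_mI_m]\!]^2=n^2+\tfrac14E(\vartheta\wedge m)\lesssim n^2+n^{3/2}m^{1/4}.$$
This proves (12).

Bound (13) is immediate for $m\le1$. Otherwise let $m'=\lfloor m/2\rfloor$ and retain only the condition $I_{m'}$, setting $\nu(j)=0$ for $j\le0$. Half the sum of the remaining signs takes the value $s$ with probability $\lesssim m^{-1/2}e^{-|s|/\sqrt m}$. Averaging over these signs bounds $\nu(w_m)$ by a constant times
$$m^{-1/2}\sum_{l\ge1}e^{-l}\sum_{j\le w_{m'}+|Z|+l\sqrt m}\nu(j),$$
where $Z$ is half the sum of the remaining slopes. Take the seminorm over the variables of $\nu$, and then over $Z$. This leaves
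$$C\alpha m^{-1/2}\,[\![I_{m'}(w_{m'}+\sqrt m)^{3/4}]\!].$$
The last seminorm is $\lesssim n^{3/4}$. For $n\ge\sqrt m$ this is clear. For $n<\sqrt m$, use $(w+\sqrt m)^{3/4}\le m^{3/8}(1+w/\sqrt m)$ and (12). ∎

We now estimate how a chain arrives near zero at a given site and how it departs from there. Let $a$ be the area accumulated up to that site. Let $A_y(n)$ be the area beyond $y$ of a chain that passes through $y$ with value $n$ and continues by (7) or its mirror image.

**Lemma 3.** *Let $M,n\ge1$.*

*(a) After a chain has crossed $d\ge1$ bonds,*
$$[\![z^a\mathbf 1\{\text{not absorbed, value}\le M\}]\!]\lesssim M^{3/4}(d\wedge\ell)^{-3/8}e^{-cd/\ell}.$$

*(b) For a right chain started at $x<r$, with $r\ge1$ and $d=r-x$,*
$$[\![z^a\mathbf 1\{n_r=n\}]\!]\lesssim n^{3/4}(d\wedge\ell)^{-3/8}(r\wedge d\wedge\ell)^{-1/2}e^{-cd/\ell}.$$

*(c) If the next $d\ge0$ steps from $y$ use the reflection rule,*
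$$[\![z^{A_y(0)}-z^{A_y(M)}]\!]\lesssim M^{3/4}\ell^{-3/8}e^{-cd/\ell}.$$

*(d) For a left chain passing through $r\ge1$,*
$$[\![z^{A_r(n-1)}-z^{A_r(n)}]\!]\lesssim n^{3/4}\ell^{-3/8}(r\wedge\ell)^{-1/2}e^{-cr/\ell}.$$

*Proof.* (a) By (P2), the current value is at least the sum of the last $m$ free increments, for every $m\le d$. The reversed free walk started from $M+1$ therefore stays positive. Apply (12) to the last $d\wedge\ell$ bonds and (9) to the others.

(b) Put $m=\lfloor(r\wedge d\wedge\ell)/2\rfloor$ and $y=r-m$. Zero is absorbing on $[y,r]$. If $n_r=n$, the reversed free walk from $n$ thus stays positive for $m$ steps and ends at $n_y$. Apply (13) with $\nu(j)=z^{\text{area up to }y}\mathbf 1\{n_y=j\}$. Its partial sums are bounded by (a).

(c) For $M>\sqrt\ell$, use (9). Otherwise, note that the upper chain follows the free walk $w$ from $M$ until it reaches zero. By (P1), the two chains have merged by then. If $y'$ is $\ell$ sites beyond $y$, the difference is therefore at most
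$$\Big(\varepsilon\sum_{m\le\ell}w_mI_m+I_\ell\Big)\,z^{A_{y'}(0)}.$$
The two factors depend on disjoint bonds. Apply (12) and (9).

(d) Put $m=r\wedge\ell$ and $y=r-m$. On these $m$ bonds, the upper chain follows the free walk from $n$ and exceeds the lower chain by one until they merge. The difference is thus at most
$$\varepsilon\sum_{j\le m}I_j\;z^{A_y(0)}+I_m\,\nu(w_m),\qquad \nu(j)=z^{A_y(j-1)}-z^{A_y(j)}.$$
The first term has seminorm $\lesssim n^{3/4}\ell^{-3/2}m^{5/8}e^{-cr/\ell}$, which suffices because $m\le\ell$. The partial sums of $\nu$ telescope and are bounded by (c). Equation (13) then handles the second term. ∎

### C. Particle motion

We now prove the Proposition. The equation for $\chi$ follows by conditioning on the first move, and (11) gives $\|\chi\|\lesssim\ell$.

Before killing, the martingale obtained by conditioning $X_*$ on the past equals $X_t+\chi(\eta(t))$. The unkilled process is stationary. Given its path, the probability of surviving to time $t$ is at least $e^{-\kappa t}$. Summing the squared jumps of the martingale gives
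$$EX_*^2\ge\kappa^{-1}\left(\|1+T\chi-\chi\|^2+\|\nabla_0\chi\|^2\right).$$
With (11), this proves (5).

For (6), symmetry lets us restrict to $(\tau_i,\tau_j)=(-1,1)$. The exchange raises sites $i+1,\dots,j$ by two. Call $[i,j+1]$ the *window*, and mark quantities for the raised interface by a tilde. In (8), pair the terms that have the same site $x$ and the same absolute height there, and drive paired chains with the same signs.

Let $\Omega$ be $3$ plus the oscillation of the free walk across the window. Then $\Omega\le b+3$ and $[\![\Omega^{3/2}]\!]\lesssim b^{3/4}$. There are three cases.

*Case 1: $x<r$.* Put $d=r-x$. Only the right chain changes, and only if $n_r\ge1$. Continue it freely from $n_r$, and let $m_*$ be the minimum of this continuation over the raised sites.

- If $m_*\ge2$, the chains differ by one on the raised sites and agree afterward.
- If $m_*\le0$, both chains are absorbed in the window, and their values there are at most $\Omega$.
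- If $m_*=1$, only the tilded chain is absorbed on the raised sites. The other has values at most $\Omega$ throughout the window. This happens for a single value $n_r=n_*\le\Omega$, determined by the variables in the window.

Hence
$$|z^{\tilde A^+}-z^{A^+}|\le z^a\mathbf 1\{n_r\ge1\}\left[C\varepsilon b^2+\mathbf 1\{n_r=n_*\}\big(1-z^{A_{j+1}(\Omega)}\big)\right].$$
Freeze the window and apply (9) and Lemma 3(b,c). Then take the seminorm over the window. The result is $\lesssim e^{-cd/\ell}R_d$, where
$$R_d=\varepsilon b^2+b^{3/4}\ell^{-3/8}(d\wedge\ell)^{-3/8}(r\wedge d\wedge\ell)^{-1/2}.$$
By (10), the independent left chain contributes $\lesssim\sqrt\ell\,e^{-c\max(x,0)/\ell}$ after summing over $k$.

*Case 2: $x>j+1$.* Put $d=x-j-1$. Only the left chain changes, and it uses the reflection rule throughout the window. The final profile steps up when it touches the initial one, and otherwise follows $\sigma$.

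In the window, the tilded final profile exceeds the other by $0$ or $2$. Indeed, when the two coincide, contact for the untilded profile implies contact for the tilded one. When they differ by two, the reverse implication holds. Consequently the areas in the window differ by at most $b$, and $\tilde n_r-n_r\in\{0,1\}$.

The value $1$ requires the tilded chain to reach zero on a raised site. Its first and last such zeros give $n_{j+1}\le\Omega$ and $\tilde n_r\le\Omega$, respectively. Thus, with $a$ the area up to $j+1$,
$$|z^{\tilde A^-}-z^{A^-}|\le z^a\left[\varepsilon b\,z^{A_r(0)}+\mathbf 1\{n_{j+1}\le\Omega,\ n_r<\Omega\}\big(z^{A_r(n_r)}-z^{A_r(n_r+1)}\big)\right].$$
Take the seminorm first to the left of the window, using (9) and Lemma 3(d). Take it next to the right, using (9) and Lemma 3(a), and finally over the window. The result is $\lesssim e^{-c(r+d)/\ell}R_d$. The independent right chain contributes $\lesssim\sqrt\ell$ after summing over $k$.

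*Case 3: $x$ lies in the window.* For $k>b+1$, none of the chains reaches zero in the window, and $0\le N-\tilde N\le b$. For $k\le b+1$, bound the weights separately, including any unpaired term. By (10), all these sites together contribute $\lesssim\varepsilon b^2\ell\,e^{-cr/\ell}$ to $\|\nabla_{ij}\chi\|$.

In Cases 1 and 2 we must still multiply by $(1-z)|x|$. The exponential factors absorb $|x|$ at the cost of a factor $\ell$, and $\varepsilon\ell^{3/2}\lesssim1$. Each $x$ therefore contributes $\lesssim e^{-c(r+d)/\ell}R_d$. Summing over $d$ and adding Case 3 gives
$$\|\nabla_{ij}\chi\|\lesssim e^{-cr/\ell}\left[b^2\ell^{-1/2}+b^{3/4}\ell^{1/4}(r\wedge\ell)^{-1/2}\right].$$
Absorbing powers of $r/\ell$ in the exponential yields (6). ∎

## IV. Puller on a fluctuating 1D interface

For neighboring bonds, the Proposition gives
$$\|\nabla_y\chi\|\lesssim\ell^{1/4}|y|^{-1/2}e^{-c|y|/\ell},\qquad y\ne0.\tag{14}$$
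For $|y|\le2$ this follows from (5), since $\nabla_y=T^y\nabla_0T^{-y}$. Inserting (14) into (4) bounds $\mathcal E(\chi)$ only by a multiple of $\ell^{1/2}\log(2\ell)$. We remove the logarithm by smoothing.

### A. Smoothing the interface

**Lemma 4.** *There is a function $g$ in the domain of $\mathcal L$ such that*
$$\mathcal L_0g+\varphi=\kappa Vg+\Theta,\qquad \|g\|\lesssim\ell,\qquad \mathcal E(g)\lesssim\ell^{1/2},$$
*where $|(\psi,\Theta)|\lesssim\ell^{1/4}\mathcal E(\psi)^{1/2}$ for every $\psi$ in that domain.*

*Proof.* For $u=0$, take $g=\chi$. For $u>0$, put
$$k_0=10+\lceil5\max(0,\log_2(1/u))\rceil,\qquad b_k=2^{\lfloor k/10\rfloor}.$$
For $k\ge k_0$, choose independent offsets $\omega_k$, uniform modulo $b_k$. Define a set $\mathcal C(\omega)$ of *cuts* consisting of:

- all sites with $|y|\le2^{k_0}$;
- the sites $\pm2^k$ for $k\ge k_0$;
- the sites with $2^k<|y|<2^{k+1}$ and $y\equiv\omega_k\pmod{b_k}$.

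The bonds between consecutive cuts form a *block*. Let $\Pi_{\mathcal C}$ be conditional expectation given the sum of the slopes in every block. Set
$$K=E_\omega\Pi_{\mathcal C(\omega)},\qquad g=K\chi .$$
The operator $K$ is a contraction, so $\|g\|\lesssim\ell$. It fixes $\varphi$ and commutes with $D_\pm$, $V$ and $\nabla_0$. Hence the asserted equation holds with
$$\Theta=D_+B_+\chi+D_-B_-\chi,\qquad B_\pm=T^{\pm1}K-KT^{\pm1}.$$

*The error term.* We have $T^{\pm1}\Pi_{\mathcal C}=\Pi_{\mathcal C\pm1}T^{\pm1}$, and $\omega\pm1$ has the same law as $\omega$. Therefore
$$B_\pm=E_\omega\big(\Pi_{\mathcal C(\omega)\pm1}-\Pi_{\mathcal C(\omega\pm1)}\big)T^{\pm1}.$$
The two sets of cuts differ at no more than four sites for each $k$, all within distance one of $2^k$ or $-2^k$. Change these sites one at a time, in order of increasing distance. The intermediate operators converge strongly, because they eventually agree on each local function.

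Each change splits or merges a block $W$ of length $\lesssim b_k$, at a distance of order $2^k$. It changes $\Pi$ by $\pm P$, where $P$ is an orthogonal projection that annihilates functions symmetric in the bonds of $W$. Every permutation of these bonds is a product of at most $|W|^2$ neighboring exchanges. Thus
$$\|Pf\|\le|W|^2\max_{y\text{ interior to }W}\|\nabla_yf\| .$$
Apply this to $f=T^{\pm1}\chi$ and to $\psi$, using $(\psi,Pf)=(P\psi,Pf)$ and (14). We obtain
$$\|B_\pm\chi\|\lesssim\ell^{1/4}\sum_{k\ge k_0}b_k^22^{-k/2}\lesssim\ell^{1/4}\tag{15}$$
and
$$|(\psi,\Theta)|\lesssim\ell^{1/4}\sup_{|y|\ge2}\|\nabla_y\psi\|\sum_{k\ge k_0}b_k^42^{-k/2}\lesssim\ell^{1/4}2^{-k_0/10}u^{-1/2}\mathcal E(\psi)^{1/2}.$$
Here we used that $D_\pm$ commute with $\nabla_y$ for $|y|\ge2$. The choice of $k_0$ gives $2^{-k_0/10}u^{-1/2}\le1$.

*The energy.* By (5) and (15), $\|Tg-g\|+\|\nabla_0g\|\lesssim\ell^{1/4}$. For $0<|y|<2^{k_0}$, the operator $\nabla_y$ commutes with $K$. By (14), these sites contribute $\lesssim uk_0\ell^{1/2}\lesssim\ell^{1/2}$ to $\mathcal E(g)$.

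Now let $2^k\le|y|<2^{k+1}$ with $k\ge k_0$. If $y$ is not a cut, then $\nabla_y\Pi_{\mathcal C}\chi=0$. If it is a cut, let $Q(f)$ be the average of $\|\nabla_{ij}f\|^2$ over $i$ in the block to its left and $j$ in the block to its right. The form $Q$ is convex and invariant under permutations within blocks. Hence
$$\|\nabla_y\Pi_{\mathcal C}\chi\|^2=Q(\Pi_{\mathcal C}\chi)\le Q(\chi)\lesssim\ell^{1/2}b_k^{3/2}2^{-k}e^{-c|y|/\ell}.$$
The last step uses (6) and $b_k^{5/4}\le2^{k/4}$.

Unless $|y|=2^k$, the site $y$ is a cut with probability $1/b_k$. The triangle inequality over $\omega$ therefore gives
$$\sum_{2^k\le|y|<2^{k+1}}\|\nabla_yg\|^2\lesssim\ell^{1/2}\left(2^kb_k^{-2}+1\right)b_k^{3/2}2^{-k}\lesssim\ell^{1/2}b_k^{-1/2}.$$
This is summable in $k$, so $\mathcal E(g)\lesssim\ell^{1/2}$.

*The domain.* The exponential factor gives $\sum_y\|\nabla_yg\|<\infty$. Let $g_n$ be the conditional expectation of $g$ given the bonds $-n,\dots,n$. Interior exchanges commute with this conditioning. Each of the two boundary exchanges changes $g_n$ by at most $2\|g_n-g_{n-1}\|$ in norm, which tends to zero. Thus $g_n\to g$ and $\mathcal Lg_n\to\mathcal L_0g+\mathcal Sg$ in $L^2$. ∎

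### B. Particle motion

Let $f=(\kappa-\mathcal L)^{-1}\varphi$, and put $\|\psi\|_\kappa^2=\kappa\|\psi\|^2+\mathcal E(\psi)$. By Lemma 4,
$$(\kappa-\mathcal L)(f-g)=\kappa(V-1)g+\Theta+\mathcal Sg .$$
Take the inner product with $f-g$. The operator $-\mathcal S$ is symmetric and nonnegative, and its form is bounded by $\mathcal E$. Cauchy–Schwarz therefore gives
$$\|f-g\|_\kappa\lesssim\kappa^{1/2}\|g\|+\ell^{1/4}+\mathcal E(g)^{1/2}\lesssim\ell^{1/4}.$$
Since $\|g\|_\kappa\lesssim\ell^{1/4}$, we conclude that $\|f\|_\kappa^2\lesssim\ell^{1/2}$.

We finish with the martingale decomposition of Kipnis and Varadhan [14]. The difference $X_t-\int_0^t\varphi(\eta(s))\,ds$ is a martingale of variance $(2q+1)t$. Also,
$$\int_0^t\varphi(\eta(s))\,ds=\kappa\int_0^tf(\eta(s))\,ds+f(\eta(0))-f(\eta(t))+\mathcal M_t,$$
where $\mathcal M_t$ is a martingale of variance $2t\mathcal E(f)$. By stationarity,
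$$\langle X_t^2\rangle\lesssim t+\left(\kappa t^2+\kappa^{-1}+t\right)\ell^{1/2}.$$
Choosing $\ell=\lceil t^{2/3}\rceil$ proves the upper bound in (1). For $t\le1$, the choice $\ell=1$ gives $\langle X_t^2\rangle\lesssim1$.

### C. Interface profile and fluctuations

Let $\Delta$ be the lattice Laplacian. The flip rates give
$$\partial_tH=\frac u2\Delta H+J,$$
$$J(x,t)=(2p_--u)P(X_t=x,\text{ valley})-(2p_+-u)P(X_t=x,\text{ hill}).$$
In the steady state the particle is in a valley with probability $1/4$, and likewise on a hill. Thus $\sum_xJ(x,t)=1$ and $|J(x,t)|\lesssim P(X_t=x)$. Solving with the lattice heat kernel gives
$$\sum_xH=t,\qquad \sum_x|H|\lesssim t,\qquad \sum_xx^2|H|\lesssim t\Big(t+\sup_{s\le t}\langle X_s^2\rangle\Big).\tag{16}$$
The upper bound in (1) now yields the tail estimate in (2). For a large fixed $A$, a mass of at least $t/2$ lies in $|x|\le At^{2/3}$. Hence $\max_xH\ge ct^{1/3}$.

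To bound the height from above, let $G$ be a two-sided simple random walk. Let $Z$ be any integer random variable, possibly dependent on $G$, with $EZ^2\le R^2$ and $R\ge1$. Split according to the dyadic size of $|Z|/R$. The inequalities of Cauchy–Schwarz, Doob and Chebyshev give
$$E|G(Z)-G(0)|\lesssim\sum_{k\ge0}(2^kR)^{1/2}2^{-k}\lesssim R^{1/2}.\tag{17}$$

At time $t$, the interface seen from the particle is such a walk, and
$$h_{x+y}(t)-h_x(t)=G(x+y-X_t)-G(x-X_t).$$
Apply (17) twice to the walk $G(x+\cdot)-G(x)$. The initial slopes have mean zero, so, uniformly in $x$,
$$|H(x+y,t)-H(x,t)|\lesssim t^{1/3}\qquad(0\le y\le t^{2/3}).$$
Averaging over $y$ and using $\sum_x|H|\lesssim t$ gives $|H(x,t)|\lesssim t^{1/3}$. This completes the proof of (2).

It remains to prove the lower bound in (1). For small fixed $\delta$ and large $t$, the height bound leaves a mass of at least $t/2$ outside $|x|\le\delta t^{2/3}$. Thus $\sum_xx^2|H|\ge ct^{7/3}$. Writing $S(t)=\langle X_t^2\rangle^{1/2}$, we conclude from (16) that
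$$\sup_{s\le t}S(s)\ge c_1t^{2/3}\qquad\text{for all large }t.$$

The increments of $X$ are stationary, so $S$ is subadditive. Let $t\ge1$ and let $m$ be a large integer. Divide any time $s\le mt$ into intervals of length $t$ and a remainder. The upper bound in (1) then gives
$$c_1(mt)^{2/3}\le\sup_{s\le mt}S(s)\le mS(t)+C_1t^{2/3}.$$
Fix $m$ so large that $c_1m^{2/3}\ge2C_1$. Then $S(t)\ge(C_1/m)\,t^{2/3}$ for every $t\ge1$, which proves the Theorem. ∎

## V. Conclusion

In the balanced steady state, the exponents $2/3$ and $1/3$ found by Bisht and Barma hold at every strength of the interface fluctuations. The reason is visible in Eq. (6). Raising a window of $b$ sites affects the expected displacement as $b^{3/4}$ rather than as $b$. The effect of distant thermal noise can therefore be summed over all scales after smoothing.

The theorem concerns the infinite line in its steady state. It does not cover a flat initial interface or rates that violate the balance condition. Nor does it cover the centered-gradient hopping rates of Ref. [9], for which $\mu$ is not stationary. It determines orders of magnitude and leaves the amplitudes open. We expect the rescaled puller to converge to the true self-repelling motion for every $u>0$, but have not proved this.
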